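# Universality of fluctuations for directed polymers and passage percolation on diamond lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smooth hierarchical recursions have Gaussian limits. For the basic nonsmooth recursion $X_{n+1}=\max_{i\le b}\sum_{j\le s}X_n^{(ij)}$, Derrida and Griffiths predicted in 1989 a universal fluctuation exponent and a universal non-Gaussian limit. We prove this prediction for all $b,s\ge2$, with an exponential rate in Wasserstein distance. The same exponent and limit govern the free energy of the directed polymer throughout its strong disorder phase. No regularity of the weights is assumed, and the moment threshold is sharp.

## 1. Introduction

Fix integers $b,s\ge2$. The graph $D_0$ is one edge, and $D_{n+1}$ consists of $b$ parallel branches, each made of $s$ copies of $D_n$ in series. Thus $D_n$ has $(bs)^n$ edges and at most $b^{s^n}$ paths between its poles, each of length $s^n$. Give the edges i.i.d. weights $\xi_e$ distributed as $\xi$, and set
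$$Z_n=\sum_{\gamma}e^{\beta\sum_{e\in\gamma}\xi_e},\qquad X_n=\frac1\beta\log Z_n\quad(\beta<\infty),\qquad X_n=\max_\gamma\sum_{e\in\gamma}\xi_e\quad(\beta=\infty).$$
The case $\beta=\infty$ is last-passage percolation, or first-passage percolation after a change of sign. In that case $X_n=T^n\xi$ in law, where
$$TX=\max_{i\le b}\sum_{j\le s}X^{(ij)}$$
and the $X^{(ij)}$ are independent copies of $X$.

### Previous results

For recursions $X_{n+1}=F(X_n^{(1)},\dots,X_n^{(k)})$ with a smooth averaging function $F$, Wehr and Woo [17] proved a central limit theorem, and Goldstein [10] proved an exponential Wasserstein rate. Both linearize $F$ on the diagonal, where our map is not differentiable.

Derrida and Griffiths [7] and Cook and Derrida [6] introduced the present model, the hierarchical counterpart of the KPZ problem. The prediction is that $X_n$ has fluctuations of order $s^{\chi n}$, with an exponent and a limit law that are universal in the low-temperature phase. The evidence is perturbative and numerical. For example, $\chi\approx0.299$ when $b=s=2$, and the data suggest that $\chi>0$ for every $b$; see Monthus and Garel [13].

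At fixed temperature, the rigorous results were bounds. For the version with weights on sites, Lacoin and Moreno [11] proved variance lower bounds of order $(s/b)^n$ if $b<s$, and of order $n$ if $b=s$. The method of Benjamini, Kalai and Schramm [2] gives an upper bound of order $s^n/n$. Limit laws were obtained when $\beta\to0$ with $n$, by Alberts, Clark and Kocić [1] and by Clark [5]. To my knowledge, neither the existence of $\chi$ nor convergence to a universal law was known for any $b,s\ge 2$.

### New results

Let $\Phi(t)=1-(1-t^s)^b$. By the Moore–Shannon inequality [14], $\Phi$ has a unique fixed point $\pi\in(0,1)$, and $\Phi'(\pi)>1$. This is the percolation threshold. We say that **strong disorder** holds in either of the following cases:

- $\beta=\infty$ and $\mathbb P(\xi=\operatorname{ess\,sup}\xi)<\pi$;
- $0<\beta<\infty$, and either $\mathbb Ee^{\beta\xi}=\infty$ or $Z_n/\mathbb EZ_n\to0$ in probability.

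Write $W_p$ for the $L^p$ Wasserstein distance.

**Theorem 1.** There exist $\lambda\in(1,\sqrt s)$ and a non-Gaussian random variable $X_*$, depending only on $(b,s)$, with the following properties. The variable $X_*$ has variance one and a positive log-concave density, and $TX_*=\lambda X_*$ in law. Put $p_*=\log(bs)/\log\lambda$. If strong disorder holds and $\mathbb E|\xi|^p<\infty$ for some $p>p_*$, then there are $m\in\mathbb R$, $c>0$, $C<\infty$ and $\rho<1$ such that
$$W_2\Big(\frac{X_n-ms^n}{c\lambda^n},\,X_*\Big)\le C\rho^n\qquad(n\ge0).\tag{1}$$

In particular $\operatorname{Var}X_n\sim c^2s^{2\chi n}$, where $\chi=\log\lambda/\log s$ lies strictly between $0$ and $1/2$ for all $b,s$. The next theorem describes the scope of the hypotheses.

**Theorem 2.**

(a) Strong disorder is necessary for (1).

(b) If (1) holds, then $\mathbb P(\xi>x)=O(x^{-p_*})$. So $p_*$ cannot be lowered.

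(c) If $b\le s$, strong disorder holds for every nonconstant $\xi$ and every $\beta\in(0,\infty)$.

### Method

The main tool is a two-sided comparison between arbitrary laws and log-concave laws (Section 4). It extends the classical fact that log-concave convolution preserves the dispersive order [12], and it is related to Rogozin's bound on densities of sums [15]. We construct a log-concave fixed point and prove its local stability (Section 5). Comparison then forces every strongly disordered orbit to grow at the rate of this fixed point (Sections 6 and 7). Finally, a strong maximum principle shows that every such orbit enters the basin of the fixed point (Section 8).

## 2. Preliminaries

We identify random variables with their laws. We write $F_X$ for the distribution function, $q_X$ for the left-continuous quantile function, $\sigma(X)$ for the standard deviation, and $\hat X=(X-\mathbb EX)/\sigma(X)$. Put
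$$\Delta F(x)=F(x+1)-F(x),\qquad Q(X,h)=\sup_x\mathbb P(x<X\le x+h).$$
Constants $c,C$ may change from line to line. The map $T$ is weakly continuous, satisfies $T(aX+t)=aTX+st$ for $a>0$, and is $bs$-Lipschitz in $W_p$. With $\kappa=\beta^{-1}\log b$,
$$W_\infty(X_{n+k},T^kX_n)\le\kappa s^k.\tag{2}$$

**Marked edges.** Mark the edges of $D_k$ independently with probability $\alpha$. The following hold with probability tending to one as $k\to\infty$.

- **(P1)** Given $\tau>0$, if $\alpha$ is small enough, every path has a marked fraction at most $\tau$.
- **(P2)** If $\alpha<\pi$, every path has an unmarked fraction at least $c(\alpha)>0$.

For (P1), the failure probability is at most $(2b\alpha^\tau)^{s^k}$. For (P2), apply (P1) with $\tau=1/2$ to the copies of $D_j$ that contain a fully marked crossing. These have probability $\Phi^{\circ j}(\alpha)$, which is small for large $j$.

**Log-concave laws.** These are always assumed nondegenerate. The *profile* of a log-concave $Y$ with density $f_Y$ is $I_Y=f_Y\circ q_Y=1/q_Y'$, extended continuously to $[0,1]$. We use the following standard facts (see [3, 4]).

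- Profiles are exactly the positive concave functions on $(0,1)$. A profile determines the law up to translation, and $I_{aY}=I_Y/a$.
- Independent sums preserve log-concavity. We write $I_1\oplus I_2$ for the profile of the sum.
- The maximum of $b$ independent copies is log-concave, with profile $MI(u)=bu^{1-1/b}I(u^{1/b})$.
- We have $\max I_Y\asymp I_Y(1/2)\asymp1/\sigma(Y)$ and $I_Y(u)\ge2I_Y(1/2)\min(u,1-u)$.
- Pointwise convergence of profiles on $(0,1)$ to a profile is equivalent to weak convergence up to translation. It implies convergence in every $W_p$, $p<\infty$, up to translation.
- Every log-concave law on $\mathbb R$ satisfies a Poincaré inequality.

For log-concave $Y$ and arbitrary $X$, write $X\succeq Y$ if $q_X-q_Y$ is nondecreasing. Equivalently, $X$ has a density with $f_X\le I_Y\circ F_X$ almost everywhere. This is the dispersive order. It ignores translations and is closed under weak limits.

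## 3. Spreading and pinning at zero temperature

Let $\mathcal C_\delta$ be the class of laws $X$ such that, for some $a$,
$$\mathbb P(X>a)\le\pi-\delta,\qquad \mathbb P(X\ge a+1)\ge\delta.$$

**Lemma 3.** For every $\delta>0$, $\sup_{X\in\mathcal C_\delta}Q(T^nX,1)\to0$.

*Proof.* Realize the weights on $D_k$ as $q(U_e)$, where $q$ is a quantile function and the $U_e$ are i.i.d. uniform. Let $Y$ be the maximal path weight, and let $\gamma$ be an optimal path chosen by a fixed rule. Suppose that $\Psi$ maps $G\subset(0,1)$ into $(0,1)$, that $q(\Psi(u))\ge q(u)+1$, and that the image of Lebesgue measure on $G$ has density at most $J$.

If $e\in\gamma$ and $U_e\in G$, replacing $U_e$ by $\Psi(U_e)$ raises $Y$ by at least one. Afterwards every optimal path uses $e$. Changing variables and summing over $e$ gives
$$\mathbb E\Big[s^{-k}\sum_{e\in\gamma}1_G(U_e);\,Y>x\Big]\le\mathbb E\Big[s^{-k}\sum_{e\in\gamma}J(U_e);\,Y>x+1\Big].\tag{3}$$

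Call $K\ge1$ *admissible* if
$$\mathbb P(T^nX>x)\le K\,\mathbb P(T^nX>x+1)+o(1)$$
as $n\to\infty$, uniformly in $x$ and in $X\in\mathcal C_\delta$. We must show that $1$ is admissible.

Take $G=(0,1-\pi+\delta)$ and let $\Psi$ map $G$ affinely onto $(1-\delta,1)$. Then (3) and (P2) show that some $K$ is admissible. The infimum of the admissible numbers is admissible. Call it $K$, and suppose that $K>1$.

An inequality $F(x+1)\le\psi(F(x))$, valid for all $x$ with $\psi$ concave, is preserved by convolution with any law, by Jensen's inequality. Taking the maximum of $b$ copies replaces $\psi(u)$ by $\psi(u^{1/b})^b$. At large times, admissibility gives this inequality with $\psi(u)=1-K^{-1}+\varepsilon'+u/K$. After $j$ more steps we obtain the concave function
$$\big(1-K^{-1}+\varepsilon'+K^{-1}u^{b^{-j}}\big)^{b^j}.$$
For $\varepsilon'=0$ this tends uniformly to $u^{1/K}$ as $j\to\infty$. Hence, for every $\varepsilon>0$, there is $n$ such that
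$$F_{T^nX}(x+1)\le F_{T^nX}(x)^{1/K}+\varepsilon\qquad(x\in\mathbb R,\ X\in\mathcal C_\delta).$$

We may therefore apply (3) to weights with law $T^nX$, taking $\Psi(u)=u^{1/K}+\varepsilon$, $G=\{\Psi<1\}$ and $J(u)=Ku^{K-1}$. By (P1), there is $\alpha>0$ such that, with high probability, half the edges of every path have $U_e\le1-\alpha$. On this event the average of $J$ along $\gamma$ is at most
$$K'=\tfrac12K\big(1+(1-\alpha)^{K-1}\big)<K.$$
Given $\tau>0$, (P1) also shows that for small $\varepsilon$ the average of $1_G$ is at least $1-\tau$ with high probability. Thus $\max\{1,K'/(1-\tau)\}$ is admissible. For small $\tau$ this contradicts minimality. ∎

**Lemma 4.** Let $p\ge1$. If $Z\le0$, $\mathbb P(Z=0)\ge\pi$ and $\|Z\|_p\le C_0$, then $\sup_k\|T^kZ\|_p\le C(C_0,p)$.

*Proof.* We have $\mathbb P(T^kZ=0)\ge\pi$ for all $k$. Fix $t>0$ and put $y_k=\mathbb P(T^kZ\ge-t)$. Considering branches with at most one nonzero term gives $y_{k+1}\ge\tilde\Phi(y_k)$, where
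$$\tilde\Phi(y)=1-\big(1-\pi^s-s\pi^{s-1}(y-\pi)\big)^b.$$
Here we used that $a^s+sa^{s-1}(y-a)$ increases in $a\le y$.

Since $\tilde\Phi(\pi)=\pi$ and $\tilde\Phi'(\pi)=\Phi'(\pi)>1$, some $y^\circ\in(\pi,1)$ satisfies $\tilde\Phi(y^\circ)\ge y^\circ$. Choose $t=t(C_0)$ so that $y_0\ge y^\circ$. Then $y_k\ge y^\circ$ for all $k$, and
$$\mathbb P(T^{k+j}Z\ge-s^jt)\ge\Phi^{\circ j}(y^\circ)\longrightarrow1\qquad(j\to\infty).$$
So there is $t'=t'(C_0,p)$ with $\mathbb P(T^kZ<-t')\le1/(2s^{p+1})$ for all $k$. If $S,S'$ are two of the branch sums in $T^{k+1}Z$, then $|T^{k+1}Z|\le\min(|S|,|S'|)$. Therefore
$$\mathbb E|T^{k+1}Z|^p\le(st')^p+\mathbb E|S|^p\,\mathbb P(|S'|>st')\le(st')^p+\tfrac12\mathbb E|T^kZ|^p.\qquad∎$$

## 4. Comparison with log-concave laws

A *monotone curve* is a continuous path $(u,v)$ in $[0,1]^2$ from $(0,1)$ to $(1,0)$, with $u$ nondecreasing and $v$ nonincreasing. It is Lipschitz when parametrized by $u-v$.

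**Lemma 5.** Let $Y_1,Y_2$ be log-concave with profiles $I_1,I_2$. Let $\Gamma$ be a monotone curve with area $a$ below it. Then
$$\int_\Gamma\min\{I_2(v)\,du,\ I_1(u)\,|dv|\}\le(I_1\oplus I_2)(a).\tag{4}$$
If both laws have support $\mathbb R$, then also
$$\int_\Gamma\max\{I_2(v)\,du,\ I_1(u)\,|dv|\}\ge(I_1\oplus I_2)(a).\tag{5}$$

*Proof.* The cases $a\in\{0,1\}$ are trivial. Assume first that both supports are $\mathbb R$. Let $z$ be the $a$-quantile of $Y_1+Y_2$, and let $\Gamma_*$ be the curve $y\mapsto(F_{Y_1}(y),F_{Y_2}(z-y))$. It has area $a$ below it. Along $\Gamma_*$,
$$I_2(v)\,du=I_1(u)\,|dv|=f_{Y_1}(y)f_{Y_2}(z-y)\,dy,$$
and this measure has total mass $(I_1\oplus I_2)(a)$.

The two curves differ on countably many open intervals of the parameter $u-v$. Over the $i$th interval they bound a lens $O_i$. Put $\epsilon_i=1$ if $\Gamma$ is the upper boundary of $O_i$, and $\epsilon_i=-1$ otherwise. Equality of the areas gives $\sum_i\epsilon_i|O_i|=0$.

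Let $\alpha_i$ and $\beta_i$ be the averages of $I_1'(u)$ and $I_2'(v)$ over $O_i$. By Fubini's theorem, replacing $\Gamma_*$ by $\Gamma$ over the $i$th interval changes $\int I_1(u)|dv|$ by $\epsilon_i|O_i|\alpha_i$. It changes $\int I_2(v)\,du$ by $\epsilon_i|O_i|\beta_i$.

Each lens lies in the rectangle spanned by its endpoints. So if $O_i$ precedes $O_j$, concavity gives $\alpha_i\ge\alpha_j$ and $\beta_i\le\beta_j$. Consequently
$$\min(\alpha_i,\beta_i)\le\max(\alpha_j,\beta_j)\qquad\text{for all }i,j.$$
There are therefore a single number $c$ and weights $\theta_i\in[0,1]$ such that $\theta_i\alpha_i+(1-\theta_i)\beta_i=c$ for every $i$. Put $\theta=\theta_i$ on the $i$th interval and $\theta=0$ elsewhere. Then
$$\int_\Gamma\theta I_1(u)|dv|+(1-\theta)I_2(v)\,du=(I_1\oplus I_2)(a)+c\sum_i\epsilon_i|O_i|=(I_1\oplus I_2)(a).$$
This proves (4) and (5).

For general supports, apply (4) to the profiles $\min\{I_i(u),\ell u,\ell(1-u)\}$ and let $\ell\to\infty$. The part of $\Gamma$ on the boundary of the square contributes nothing to (4). ∎

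**Corollary 6.** If $Y$ is log-concave and $X\succeq Y$, then $TX\succeq TY$.

*Proof.* Suppose that $X_i\succeq Y_i$ for $i=1,2$. Apply (4) to the curve $x\mapsto(F_{X_1}(x),F_{X_2}(z-x))$. Along it, $f_{X_1}(x)f_{X_2}(z-x)\,dx$ is at most each of the two measures in (4). So $X_1+X_2\succeq Y_1+Y_2$. For maxima, $f\le I\circ F$ implies $(F^b)'\le MI\circ F^b$. ∎

To treat laws without densities, we need versions for finite differences. For a profile $J$ and $\varepsilon<1/4$, define the profile
$$J^\varepsilon(u)=(1-4\varepsilon)^{-1}J\big(\varepsilon+(1-2\varepsilon)u\big).$$
If $|u-u'|\le\varepsilon$, then $\varepsilon+(1-2\varepsilon)u=(1-4\varepsilon)u'+4\varepsilon t$ for some $t\in[0,1]$. Hence
$$J^\varepsilon(u)\ge J(u')\qquad\text{whenever }|u-u'|\le\varepsilon.\tag{6}$$

In the next two lemmas, $F_1,F_2$ are arbitrary distribution functions with quantile functions $q_1,q_2$, and $F_S$ is the distribution function of the independent sum.

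**Lemma 7.** Suppose that $\Delta F_i\le J_i\circ F_i$, where $J_i\le\eta$ are profiles and $\eta$ is small. Choose $\varepsilon\in[\sqrt\eta,2\sqrt\eta]$ with $2/\varepsilon$ an integer. Then
$$\Delta F_S\le(J_1^{2\varepsilon}\oplus J_2^{2\varepsilon})^\varepsilon\circ F_S+2\eta^{3/2},\qquad \Delta(F_1^b)\le MJ_1\circ F_1^b+b^2\eta^2.$$

*Proof.* The second bound follows from the mean value theorem. For the first, fix $z$. Let $A$ and $B$ be the subsets of the unit square where $q_1(u)+q_2(v)$ is at most $z$ and at most $z+1$, respectively. Then $|A|=F_S(z)$ and $|B\setminus A|=\Delta F_S(z)$. If a vertical section of $A$ ends at height $v$, the corresponding section of $B\setminus A$ has length at most $J_2(v)$. The analogous statement holds for horizontal sections.

Complete the upper boundary of $A$ to a monotone curve. Let $(u_k,v_k)$ be its point with $u-v=-1+k\varepsilon$. Consider the part $B_k$ of $B\setminus A$ on which $u-v+1\in[k\varepsilon,(k+1)\varepsilon]$. Projecting a point of $B_k$ vertically onto the curve increases $u-v$ by at most $\eta$. The projection therefore has $u\in[u_k,u_{k+1}+\eta]$ and $v\in[v_{k+1}-\eta,v_k]$. By (6),
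$$|B_k|\le J_2^{2\varepsilon}(v)(u_{k+1}-u_k)+\eta^2\qquad\text{for every }v\in[v_{k+1},v_k].$$
The symmetric bound holds for horizontal projections. So, with $\Gamma$ the polygon through the points $(u_k,v_k)$,
$$|B\setminus A|\le\int_\Gamma\min\{J_2^{2\varepsilon}(v)\,du,\ J_1^{2\varepsilon}(u)|dv|\}+2\eta^2/\varepsilon.$$
The area below $\Gamma$ is within $\varepsilon$ of $|A|$. Apply (4) and then (6). ∎

Call a log-concave law *regular* if its log-density is Lipschitz on $\mathbb R$. Sums and maxima preserve regularity.

**Lemma 8.** Fix regular $Y_1,Y_2$ with profiles $I_1,I_2$. If $\Delta F_i\ge\eta I_i\circ F_i$, then
$$\Delta F_S\ge(1-o(1))\,\eta\,(I_1\oplus I_2)\circ F_S,\qquad \Delta(F_1^b)\ge\eta\,MI_1\circ F_1^b.$$
Here $o(1)\to0$ as $\eta\to0$, uniformly in $F_1,F_2$ and in the argument.

*Proof.* The second bound follows from convexity of $u^b$. For the first, fix $z$ with $a=F_S(z)\in(0,1)$; the other cases are trivial. Let $\nu$ be the law of $(Y_1,Y_2)$. Let $A,B\subset\mathbb R^2$ be the sets where $\sum_iq_i(F_{Y_i}(y_i))$ is at most $z$ and at most $z+1$.

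By the hypothesis and regularity, every vertical or horizontal section of $A$ with a finite endpoint is extended in $B$ by at least $\eta'=\eta e^{-C\eta}$.

The boundary of $A$ is parametrized by $y_1-y_2\in\mathbb R$. Put $\varepsilon=\sqrt\eta$, and let $P_k$ be the boundary point with $y_1-y_2=k\varepsilon$. Write $P_{k+1}-P_k=(l_k,-l_k')$, so that $l_k+l_k'=\varepsilon$. Using vertical or horizontal sections, we find a subset of $B\setminus A$ of area at least
$$\eta'\big(\max(l_k,l_k')-\eta'\big)=(1-o(1))\,\eta\max(l_k,l_k').$$
This subset lies in the strip $k\varepsilon<y_1-y_2<(k+1)\varepsilon$, within distance $2\varepsilon$ of $P_k$. There the density of $\nu$ is constant up to a factor $1+O(\varepsilon)$. So, with $\Gamma$ the polygon through the $P_k$,
$$\nu(B\setminus A)\ge(1-o(1))\,\eta\int_\Gamma f_{Y_1}(y_1)f_{Y_2}(y_2)\max(dy_1,|dy_2|).$$

Pass to the coordinates $(F_{Y_1},F_{Y_2})$ and complete the curve along the sides of the square, where the integrand of (5) vanishes. By (5), the integral is at least $(I_1\oplus I_2)(a')$, where $a'$ is the $\nu$-measure below $\Gamma$. The region below $\Gamma$ lies between the translates $A\pm(\varepsilon,\varepsilon)$. By regularity, both $a'/a$ and $(1-a')/(1-a)$ are $1+O(\varepsilon)$. Concavity then gives $(I_1\oplus I_2)(a')\ge(1-O(\varepsilon))(I_1\oplus I_2)(a)$. ∎

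## 5. The fixed point and its local stability

**Proposition 9.** There are $\lambda\in(1,\sqrt s]$ and a non-Gaussian log-concave $X_*$ of variance one with $TX_*=\lambda X_*$. Its support is $\mathbb R$, and its profile $I_*$ is strictly concave.

*Proof.* The profiles with $I(1/2)=1$ form a compact convex subset of $L^1(0,1)$. The map $I_Y\mapsto I_{TY}/I_{TY}(1/2)$ is continuous on this set. Schauder's theorem gives a log-concave $Y$ with $TY=\lambda Y+\text{const}$ for some $\lambda>0$.

Lemma 3, applied to a multiple of $Y$, gives $\lambda>1$. The maximal path weight on $D_n$ has squared gradient $s^n$ almost everywhere. The tensorized Poincaré inequality thus gives $\lambda^{2n}\le Cs^n$, so $\lambda\le\sqrt s$. Since $\lambda\ne s$, we can translate and scale $Y$ to obtain $X_*$.

A finite endpoint $x$ of the support satisfies $sx=\lambda x$, so $x=0$. The case $X_*\ge0$ is impossible, because $\lambda\mathbb EX_*=\mathbb ETX_*>s\mathbb EX_*$. If $X_*\le0$, then (P1) gives $\mathbb P(\lambda^nX_*\le-cs^n)\to1$ for some $c>0$, which is also impossible.

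Let $S$ be the sum of $s$ copies of $X_*$, and let $H$ be its distribution function. The distribution function and density of $X_*$ satisfy
$$F_*(x)=H(\lambda x)^b,\qquad f(x)=\lambda bH(\lambda x)^{b-1}H'(\lambda x).\tag{7}$$
Suppose that $\log f$ is affine on an interval. Then so is $\log H$, and $I_S(u)=tu$ on an interval for some $t>0$. By concavity this identity extends down to $u=0$. Near $-\infty$ we get $H(x)=Ce^{tx}$ and $F_*(x)=C^be^{b\lambda tx}$. So $\mathbb Ee^{-tX_*}<\infty=\mathbb Ee^{-tS}$, a contradiction. Thus $\log f$, and hence $I_*$, is strictly concave.

Finally, the $b$th power of a Gaussian distribution function has different quadratic decay rates in its two tails. By (7), $X_*$ is not Gaussian. ∎

Fix this pair $(\lambda,X_*)$, and fix any $p>p_*$. Note that $p_*>2$. Let $w(x)=(1+|x|)^{p-1}$, let $\mathcal B=L^1(w\,dx)$ with norm $\|\cdot\|$, and put
$$d(X,Y)=\|F_X-F_Y\|,\qquad D(X)=d(\hat X,\hat X_*).$$
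The quantile coupling shows that $W_p^p\le Cd$, and that $d\le CW_p$ on bounded subsets of $L^p$. Also $w(x+y)\le w(x)w(y)$, so convolution is bounded on $\mathcal B$.

Let $\mu_*$ be the law of $X_*$. For a law $\mu$ with finite $p$th moment, define
$$A_\mu E(x)=bH(\lambda x)^{b-1}\,(E*\mu^{*(s-1)})(\lambda x),\qquad A=A_{\mu_*},\qquad L=sA.$$
The operator $L$ is the linearization of $\mathcal T=\lambda^{-1}T$ at $X_*$. By (7), $L(\varphi f)=(\Lambda\varphi)f$, where
$$\Lambda\varphi(x)=\frac s\lambda\,\mathbb E\big[\varphi(X_*^{(1)})\mid S=\lambda x\big]$$
and $X_*^{(1)}$ is the first summand of $S$. In particular $\Lambda1=s/\lambda$ and $\Lambda x=x$. Put $\mathcal V=\operatorname{span}\{f,xf\}$.

**Lemma 10.** There is $\theta<1$ such that
$$\|A^j\|\le C\theta^j,\qquad \operatorname{dist}(L^jE,\mathcal V)\le C\theta^j\|E\|.$$
If $\varphi$ is Lipschitz, nondecreasing and nonconstant, then $L^j(\varphi f)\to\ell(\varphi)\,xf$ modulo multiples of $f$, with $\ell(\varphi)>0$.

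*Proof.* **Positivity.** The following is a strict form of Efron's monotonicity theorem [8]. Let $g=f^{*(s-1)}$. For Lipschitz $\varphi$, the function $\Lambda\varphi$ is $C^1$, and
$$(\Lambda\varphi)'(x)=s\operatorname{Cov}\big(\varphi(X_*^{(1)}),\,(\log g)'(\lambda x-X_*^{(1)})\mid S=\lambda x\big).$$
The second function is nondecreasing and nonconstant in $X_*^{(1)}$, and the conditional law has full support. So $(\Lambda\varphi)'>0$ everywhere if $\varphi$ is nondecreasing and nonconstant. Since $\Lambda x=x$, it follows that $\Lambda$ does not increase Lipschitz constants.

**Quasi-compactness.** If $V$ has law $\mu^{*(s-1)}$, the adjoint of $A_\mu$ is
$$A_\mu^*\psi(y)=\frac b\lambda\,\mathbb E\big[H(y+V)^{b-1}\psi((y+V)/\lambda)\big].\tag{8}$$
By dominated convergence,
$$\limsup_{|y|\to\infty}L^*w(y)/w(y)\le bs\lambda^{-p}<1.$$
So $E\mapsto L(E1_{|y|>R})$ has norm less than one for large $R$. The operator $E\mapsto L(E1_{|y|\le R})$ is compact, because $y\mapsto L\delta_y$ is continuous into $\mathcal B$. Hence $L$ has essential spectral radius less than one.

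**The remaining spectrum.** Work in $\mathcal B/\mathbb Rf$, writing $\varphi$ for the class of $\varphi f$. Let $\Pi$ be the spectral projection for the eigenvalues of modulus at least one. Its range $P$ is finite-dimensional and contains $x$. On its kernel, $L^j$ decays exponentially in norm.

Lipschitz functions are dense, so $\Pi$ maps them onto $P$. Their orbits are bounded in the quotient. Hence $L|_P$ is diagonalizable over $\mathbb C$, with eigenvalues of modulus one. Choose $n_j\to\infty$ with $L^{n_j}|_P\to\mathrm{Id}$. Then $\Pi=\lim_jL^{n_j}$. It follows that all elements of $P$ are Lipschitz, and that $\Pi$ preserves monotonicity of Lipschitz functions.

Let $\chi_R(x)=\max(-R,\min(x,R))$. As $R\to\infty$, $\Pi\chi_R\to x$ in $P$, and therefore in Lipschitz seminorm. Fix $R$ with $(\Pi\chi_R)'\ge1/2$. If $\varphi$ is Lipschitz, nondecreasing and nonconstant, then $\Lambda\varphi-\delta\chi_R$ is nondecreasing for some $\delta>0$. So $(\Pi\Lambda\varphi)'\ge\delta/2$. Applying $L^{n_j-1}$ and letting $j\to\infty$ gives
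$$(\Pi\varphi)'\ge\delta/2.\tag{9}$$

For $\psi\in P$, the function $\psi-(\operatorname{ess\,inf}\psi')x$ lies in $P$, is nondecreasing, and has a derivative with essential infimum zero. By (9) it is constant. So $P=\mathbb Rx$, and (9) gives $\ell(\varphi)>0$. Finally, $L$ has spectral radius $s/\lambda$ on $\mathcal B$, so $A$ has spectral radius $1/\lambda<1$. ∎

**Proposition 11.** There are $\varepsilon_1>0$, $\rho<1$ and $C$ with the following property. Suppose that $D(Y_0)\le\varepsilon_1$ and that, up to translation,
$$W_p(Y_{j+1},TY_j)\le e_j\,\sigma(Y_j),\qquad e_j\le\varepsilon_1\qquad(j<n).$$
Then
$$D(Y_n)\le C\Big(\rho^nD(Y_0)+\sum_{j<n}\rho^{n-j}e_j\Big),\qquad \Big|\log\frac{\sigma(Y_{j+1})}{\lambda\sigma(Y_j)}\Big|\le C\big(D(Y_j)+e_j\big)\quad(j<n).$$

*Proof.* Let $X$ have law $\mu$ and distribution function $F_*+E$. All $o(\cdot)$ terms refer to $\|E\|\to0$. In this limit $\sup|E|\to0$, since $F_*$ is continuous. If $G,G'\in\mathcal B$, then
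$$\|G*(\mu-\mu_*)\|=\|G'*E\|\le\|G'\|\,\|E\|.\tag{10}$$
Note that $f'\in\mathcal B$, by log-concavity.

The distribution function of $\mu^{*s}$ differs from $H$ by
$$\sum_{j=0}^{s-1}E*\mu^{*j}*\mu_*^{*(s-1-j)}.$$
By (10), each term with $j<s-1$ equals $E*\mu_*^{*(s-1)}+O(\|E\|^2)$. Taking $b$th powers gives
$$F_{\mathcal TX}-F_*=\big((s-1)A+A_\mu\big)E+o(\|E\|).\tag{11}$$

The operator $A_\mu$ need not approach $A$ in norm. We use two substitutes.

1. $A_\mu A=A^2+o(1)$ in norm. This follows from (10), since $\|(AG)'\|\le C\|G\|$.
2. For fixed $j$ and $\mu_1,\dots,\mu_j\to\mu_*$ in $d$, we have $\|A_{\mu_j}\cdots A_{\mu_1}\|\le\|A^j\|+o(1)$.

To see the second, note from (8) that $A^*$ preserves the class of $\psi$ with $|\psi|+|\psi'|=O(w)$. For such $\psi$, integration by parts gives $|A_\mu^*\psi-A^*\psi|\le o(1)w$. Positivity and induction give
$$A_{\mu_1}^*\cdots A_{\mu_j}^*w\le(A^*)^jw+o(1)w,$$
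which is the claim.

Fix $k$ and let $\mu_j$ be the law of $\mathcal T^{j-1}X$. Iterate (11), and expand the product according to the first step at which the term $(s-1)A$ is chosen. By the first substitute, all later factors can be replaced by $L$. So
$$F_{\mathcal T^kX}-F_*=\frac{s-1}s\sum_{j=0}^{k-1}L^{k-j}A_{\mu_j}\cdots A_{\mu_1}E+A_{\mu_k}\cdots A_{\mu_1}E+o(\|E\|).$$
By the second substitute and Lemma 10, this is within $(C(k+1)\theta^k+o(1))\|E\|$ of $\mathcal V$.

The distribution function of $(1+\alpha)X_*+t$ is $F_*-(t+\alpha x)f+o(|\alpha|+|t|)$ in $\mathcal B$. The first two moments are Lipschitz in $d$. Hence, for $Y$ near $X_*$ and small $\alpha,t$,
$$D(Y)+|\sigma(Y)-1-\alpha|\le C\,d\big(Y,(1+\alpha)X_*+t\big).\tag{12}$$

Normalize $X$ to have the mean and variance of $X_*$, so that $\|E\|\le CD(X)$, and choose $k$ large. For small $D(X)$ we obtain
$$D(T^kX)\le\tfrac12D(X),\qquad D(TX)+\Big|\frac{\sigma(TX)}{\lambda\sigma(X)}-1\Big|\le CD(X).$$
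Since $T$ is Lipschitz in $W_p$, it follows that
$$D(Y_{j+k})\le\tfrac12D(Y_j)+C(e_j+\dots+e_{j+k-1})$$
as long as $D(Y_j)$ is small. Both assertions follow by induction. ∎

Taking $e_j=0$, we see that if $D(Y)\le\varepsilon_1$, then
$$\lambda^{-n}(T^nY-\mathbb ET^nY)\to c(Y)\hat X_*,\qquad \big|\log\big(c(Y)/\sigma(Y)\big)\big|\le CD(Y).\tag{13}$$
The amplitude $c(Y)$ is strictly monotone in the following sense.

**Lemma 12.** Let $I\le I_*$ be a profile that differs from $I_*$, but only on a compact subset of $(0,1)$. There is a log-concave $Y$ with $I_Y\ge I$, $D(Y)\le\varepsilon_1$ and $c(Y)>1$.

*Proof.* Let $Y_t$ have profile $(1-t)I_*+tI$. Integrating $q'=1/I_{Y_t}$, we can take $Y_t=X_*+t\varphi(X_*)+O(t^2)$, with a uniform error and
$$\varphi'=(1-I/I_*)\circ F_*\ge0.$$
So $F_{Y_t}=F_*-t\varphi f+o(t)$ in $\mathcal B$. By (10) and (11), for each fixed $k$,
$$F_{\mathcal T^kY_t}=F_*-tL^k(\varphi f)+o(t).$$
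Lemma 10, (12) and (13) now give
$$c(Y_t)=c(\mathcal T^kY_t)\ge1+t\ell(\varphi)-t\delta_k-o(t),$$
where $\delta_k\to0$. Choose $k$ large and then $t$ small. ∎

## 6. Growth bounds for arbitrary laws

**Proposition 13.** There are $\eta_0\in(0,1/2)$ and $C$ such that, for every law $X$ and every $h>0$,
$$Q(X,h)\le\eta_0\quad\Longrightarrow\quad Q(T^nX,h)\le C\lambda^{-n}\quad\text{for all }n.$$

*Proof.* Scale so that $h=1$, and use Section 5 with $p=p_*+1$. Let $Y^\circ$ be $X_*$ conditioned on a compact interval so large that $D(Y^\circ)\le\varepsilon_1$. Its profile is bounded away from zero. Let $Y_0$ be a large multiple of $Y^\circ$, with profile $J_0$, and put $\eta_0=\min J_0$. Then $\Delta F_X\le J_0\circ F_X$.

Apply Lemma 7 to the $s-1$ sums and the one maximum in each step. This produces log-concave laws $Y_n$ with profiles $J_n$ such that
$$\Delta F_{T^nX}\le J_n\circ F_{T^nX}.$$
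The construction of $Y_{n+1}$ differs from that of $TY_n$ by a bounded number of operations $J\mapsto J^\varepsilon$ and $J\mapsto J+\varepsilon\max J$, each with $\varepsilon\le C\sigma(Y_n)^{-1/2}$.

A log-concave law with standard deviation $\sigma$ has $q'(u)\le C\sigma/\min(u,1-u)$. With the median placed at zero, either operation therefore changes $q(u)$ by at most
$$C\varepsilon|q(u)|+C\sigma\log\Big(1+\frac{\varepsilon}{\min(u,1-u)}\Big).$$
This has $L^p$ norm at most $C\sigma\varepsilon^{1/p}$. So Proposition 11 applies with $e_n=C\sigma(Y_n)^{-1/(2p)}$.

If $\sum_{j<n}e_j\le\varepsilon_1$, that proposition gives $\sigma(Y_j)\ge c\lambda^j\sigma(Y_0)$ for $j\le n$. Then
$$\sum_{j\le n}e_j\le C\sigma(Y_0)^{-1/(2p)}\le\varepsilon_1,$$
provided $\sigma(Y_0)$ was chosen large. By induction the construction continues for all $n$, and $\max J_n\le C\lambda^{-n}$. ∎

Define the *inner scale* of a law by
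$$r(X)=\sup\{h\ge0:Q(X,h)\le\eta_0\}.$$
Chebyshev's inequality gives $r(X)\le5\sigma(X)$, and $|r(X)-r(Y)|\le2W_\infty(X,Y)$. Since $Q(X,jh)\le jQ(X,h)$ for integers $j\ge1$, Proposition 13 gives constants $c,k_0$ such that
$$r(T^kX)\ge c\lambda^kr(X)\qquad(k\ge k_0).\tag{14}$$

**Proposition 14.** If $X$ has moments of all orders, then $\liminf_nr(T^nX)^{1/n}\le\lambda$.

*Proof.* Let $Y$ have the Laplace law. It is regular, with profile $I(u)=\min(u,1-u)$. For large $a$, the law $Y^+$ with profile $\min(I_*,aI)$ has $D(Y^+)\le\varepsilon_1$, and $aY^+\succeq Y$. Corollary 6 and (13) give $I_{T^kY}(1/2)\ge c\lambda^{-k}$.

Fix $\lambda'>\lambda$. By concavity we can choose $k$ with $I_{T^kY}\ge2\lambda'^{-k}I$. Finitely many applications of Lemma 8 give $\eta_1\in(0,1)$ such that, for all $\eta\le\eta_1$ and all laws $Z$,
$$\Delta F_Z\ge\eta I\circ F_Z\quad\Longrightarrow\quad\Delta F_{T^kZ}\ge\lambda'^{-k}\eta\,I\circ F_{T^kZ}.$$

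If $Z$ takes values in an interval of length one, the hypothesis holds with $\eta=\eta_1$. So, for $n$ divisible by $k$, the distribution function $F$ of $T^nZ$ satisfies
$$\Delta F\ge\eta_1\lambda'^{-n}\min(F,1-F).$$
Iterating away from the median shows that an interval of length $C\lambda'^n$ carries mass at least $3/4$, uniformly in $Z$.

For any $\varepsilon>0$, all $(bs)^n$ weights with law $X$ lie in $[-e^{\varepsilon n},e^{\varepsilon n}]$ with probability tending to one. Truncating and scaling give $r(T^nX)\le Ce^{\varepsilon n}\lambda'^n$ for large $n$ divisible by $k$. Let $\varepsilon\downarrow0$ and $\lambda'\downarrow\lambda$. ∎

The next lemma controls moments by the inner scale. Fix $p>p_*$, and put $R(X)=\|X-\mathbb EX\|_p$.

**Lemma 15.** Let $\vartheta>(bs)^{1/p}$. For every sufficiently large $k$, there are $K$ and $C$ such that
$$R(T^kX)\le\vartheta^kR(X)+C\,r(T^KX)\qquad\text{for all }X\in L^p.$$

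*Proof.* Suppose this fails for a given $k$. Then there are centered $Y_i$ with $\|Y_i\|_p=1$ and
$$R(T^kY_i)>\vartheta^k+i\,r(T^iY_i).$$
The left side is bounded, so $r(T^iY_i)\to0$. Pass to a weak limit $Z$ of the $Y_i$.

If $\mathbb P(Z=\operatorname{ess\,sup}Z)<\pi$, there are $a$ and $\delta>0$ with $\mathbb P(Z\ge a)<\pi-\delta$ and $\mathbb P(Z>a+\delta)>\delta$. Then $Y_i/\delta\in\mathcal C_\delta$ for large $i$. Lemma 3 gives $r(T^iY_i)\ge\delta$ eventually, a contradiction.

So $Z$ has an atom of mass at least $\pi$ at its essential supremum $z$, and $|z|\le\pi^{-1/p}$. Lemma 4 gives $R(T^kZ)\le C_1$, with $C_1$ independent of $k$ and $Z$.

Couple so that $Y_i=Z+G_i$ with $G_i\to0$ almost surely. Then $\|G_i\|_p\le2$ and $\mathbb E|G_i|^{p/2}\to0$. Among $(bs)^k$ independent copies of $|G_i|$, the largest has $L^p$ norm at most $2(bs)^{k/p}$. The second largest tends to zero in $L^p$, because
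$$\mathbb E\min(|G_i|,|G_i'|)^p\le(\mathbb E|G_i|^{p/2})^2.$$
The sum of these copies bounds $|T^kY_i-T^kZ|$. Hence
$$\vartheta^k\le\limsup_iR(T^kY_i)\le C_1+4(bs)^{k/p},$$
which is false for large $k$. ∎

## 7. Strong disorder forces spreading

We need one piece of notation. The graph $D_{n+k}$ consists of $N=(bs)^k$ blocks $e$, each a copy of $D_n$. Let $X_e$ be the free energy of block $e$. At each level $n,\dots,n+k-1$, there are $s-1$ blocks in series with the block containing $e$. Let $V_e$ be the sum of the free energies of all these blocks. Then $V_e$ is independent of $X_e$, its law $V_{n,k}$ does not depend on $e$, and
$$X_{n+k}\ge X_e+V_e.\tag{15}$$

**Proposition 16.** Under strong disorder, $\sup_nr(X_n)=\infty$.

*Proof.* If $\beta=\infty$, a positive multiple of $\xi$ lies in some $\mathcal C_\delta$, and the claim follows from Lemma 3 and (14). Otherwise scale so that $\beta=1$. We assume that $r(X_n)$ is bounded, and show that strong disorder fails.

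**Step 1: tightness on the right.** Let $a_n=q_{X_n}(1-\pi/2)$. If $\delta\le\pi/2$ and $\mathbb P(X_n\ge a_n+h)\ge\delta$, then $X_n/h\in\mathcal C_\delta$. Lemma 3 and (2) give $r(X_{n+k})\ge h-2\kappa s^k$ for some $k=k(\delta)$. So $h\le C(\delta)$, and $X_n-a_n$ is tight on the right.

It follows that $X_{n+1}-sa_n$ is tight on the right. It is also nonnegative with probability at least $(\pi/2)^s$. Comparing with $X_{n+1}-a_{n+1}$ shows that $a_{n+1}-sa_n$ is bounded. Thus $a_n=ms^n+O(1)$ for some $m$.

Subtract $m$ from $\xi$, which does not affect strong disorder. Then $u_n(x)=\mathbb P(X_n\ge x)$ satisfies
$$\lim_{x\to\infty}\sup_nu_n(x)=0,\qquad u_n(-C_0)\ge\pi/2.\tag{16}$$

**Step 2: a tail criterion.** Let $t'>0$. Suppose there is $k$ such that, for each $n$, some $v_n\ge0$ satisfies
$$N\,\mathbb P(V_{n,k}\ge-v_n)\ge3e^{t'v_n}.\tag{17}$$
We claim that $u_n(x)\le Ce^{-t'x}$ for all $n$ and $x$.

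Choose $x_1$ with $\sup_nu_n(x_1)\le N^{-2}$. For $x\ge x_1$, (15) and Bonferroni's inequality give
$$u_{n+k}(x-v_n)\ge Nu_n(x)\,\mathbb P(V_{n,k}\ge-v_n)-N^2u_n(x)^2\ge2e^{t'v_n}u_n(x).$$
So both $u_n(x)$ and $e^{t'x}u_n(x)$ at least double under the move $(n,x)\mapsto(n+k,x-v_n)$. If $u_n(x)>0$, repeated moves must reach a point below $x_1$, since probabilities are at most one. Hence $e^{t'x}u_n(x)\le e^{t'x_1}$.

**Step 3: a first exponential moment.** Summing over the $b^k$ blocks adjacent to the initial pole, we have
$$Z_{n+k}=\sum_ee^{X_e+V_e}.\tag{18}$$
Choose $k$ with $s^k\pi/4\ge6$, and then $x_2>0$ with $b^k\sup_nu_n(x_2)\le\pi/4$. With probability at least $\pi/4$, we have $X_{n+k}\ge-C_0$ and all the $X_e$ in (18) are less than $x_2$. On this event some $V_e\ge-v$, where $v=C_0+x_2+k\log b$.

So $N\,\mathbb P(V_{n,k}\ge-v)\ge6$, and (17) holds with $t'=(\log2)/v$. Thus $\sup_n\mathbb Ee^{tX_n}<\infty$ for some $t>0$.

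**Step 4: bootstrap.** Suppose that $\sup_n\mathbb Ee^{tX_n}<\infty$ for some $t\in(0,1]$. Apply the subadditive function $z\mapsto\min(z^t,1)$ to (18). By (16) and independence,
$$c\le b^k\,\mathbb E\max(e^{tX_n},1)\;\mathbb E\min(e^{tV_{n,k}},1).$$
So $\mathbb E\min(e^{tV_{n,k}},1)\ge cb^{-k}$, uniformly in $n$ and $k$.

Let $t<t'<t\log(bs)/\log b$. If, for some $n$, no $v_n\ge0$ satisfies (17), then
$$\mathbb E\min(e^{tV_{n,k}},1)\le\int_0^\infty te^{-tv}\min(1,3e^{t'v}/N)\,dv\le C(bs)^{-kt/t'}.$$
This is impossible for large $k$. By Step 2, the exponential moments of all positive orders less than $t\log(bs)/\log b$ are bounded in $n$.

After finitely many repetitions we get $\sup_n\mathbb EZ_n<\infty$. By (16), $Z_n/\mathbb EZ_n$ does not tend to zero in probability. ∎

## 8. Proof of Theorem 1

Write $r_n=r(X_n)$, $R_n=R(X_n)$ and $\sigma_n=\sigma(X_n)$. Choose $(bs)^{1/p}<\vartheta<\lambda_1<\lambda$.

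**Step 1: compactness.** By (2) and (14), $r_{n+k}\ge c\lambda^kr_n-2\kappa s^k$ for $k\ge k_0$. Choose $k_1\ge k_0$ so that $c\lambda^k\ge2\lambda_1^k$ for $k\ge k_1$. Once $r_n$ is large, we get $r_{n+k}\ge\lambda_1^kr_n$ for $k_1\le k\le2k_1$, and hence for all $k\ge k_1$. By Proposition 16, therefore,
$$r_n\to\infty,\qquad r_{n+k}\ge\lambda_1^kr_n\quad(n\text{ large},\ k\ge k_1).\tag{19}$$

Lemma 15 and (2) give $R_{n+k}\le\vartheta^kR_n+Cr_{n+K}+C$ for some $k\ge k_1$ and some $K$. For large $n$, the ratios $y_n=R_n/r_{n+K}$ thus satisfy $y_{n+k}\le(\vartheta/\lambda_1)^ky_n+C$, so they are bounded. Since also $R_{n+K}\le CR_n+C$, we obtain
$$r_n\asymp\sigma_n\asymp R_n\qquad(n\text{ large}).$$

Let $\Omega$ be the set of weak limit points of $(\hat X_n)$. It is nonempty, bounded in $L^p$, and compact in $W_{p'}$ for every $p'<p$. Its elements have mean zero and variance one. Since $\sigma_n\to\infty$, (2) shows that $Z\mapsto\widehat{TZ}$ maps $\Omega$ onto itself.

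Since $r_n\asymp\sigma_n$, there is $h_0>0$ with $Q(Z,h_0)\le\eta_0$ for all $Z\in\Omega$. Together with (14), and compactness for $k<k_0$, this gives
$$c\lambda^k\le\sigma(T^kZ)\le r(T^kZ)/h_0\qquad(Z\in\Omega,\ k\ge0).\tag{20}$$

**Step 2: elements of $\Omega$ have all moments.** Let $\tau(t)=\sup_{Z\in\Omega}\mathbb P(|Z|>t)$, so that $\tau(t)=O(t^{-p})$. Put $N=(bs)^k$ and $a=c\lambda^k/2$, with $c$ as in (20). Choose $k$ so that $Na^{-p}\le1/2$.

Each $Z\in\Omega$ equals $\widehat{T^kZ'}$ for some $Z'\in\Omega$, and $|T^kZ'|$ is at most a sum of $N$ independent copies of $|Z'|$. For large $t$, the event $|Z|>t$ thus forces one copy to exceed $at$, or two copies to exceed $at/(3N)$. Hence
$$\tau(t)\le N\tau(at)+N^2\tau\big(at/(3N)\big)^2.$$
If $\tau(t)=O(t^{-q})$ with $q\ge p$, iterating this inequality gives $\tau(t)=O(t^{-2q})$. So all moments are finite.

**Step 3: orbits with the exact growth rate.** Fix $Z\in\Omega$, and put $g_k=\log(\sigma(T^kZ)/\lambda^k)$. By (20), applied along the orbit, $g_j\ge g_i-C_1$ whenever $j\ge i$. By (20) and Proposition 14, $\liminf_kg_k/k\le0$.

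It follows that there are arbitrarily long intervals on which $g$ oscillates by at most $C_2=2C_1+1$. Otherwise, for some $l$, every interval $[k,k+l]$ would contain $i<j$ with $g_j-g_i>C_2$. This would give $g_{k+l}\ge g_k+1$ for all $k$, and hence linear growth.

Rescale at the midpoints of these intervals and take a diagonal limit. We obtain a two-sided sequence of centered laws $(Y_n)_{n\in\mathbb Z}$ with
$$Y_{n+1}=\lambda^{-1}(TY_n-\mathbb ETY_n),\qquad \hat Y_n\in\Omega,\qquad e^{-C_2}\le\sigma(Y_n)\le e^{C_2}.$$
Let $\Omega'$ be the set of all laws that occur in such sequences. It is nonempty and compact.

**Step 4: elements of $\Omega'$ dominate a multiple of $X_*$.** Take a sequence as above, and put $h_1=h_0e^{-C_2}$. Proposition 13, applied to $Y_{-k}$, gives
$$Q(Y_0,h_1\lambda^{-k})\le C\lambda^{-k}\qquad\text{for all }k.$$
So the elements of $\Omega'$ have uniformly bounded densities. These densities are continuous, since each law is an affine image of $TY$ for some $Y\in\Omega'$, and a convolution of two bounded densities is continuous.

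The law $Y^\circ$ from the proof of Proposition 13 has a profile bounded away from zero. So there is $\delta>0$ with $Y\succeq\delta Y^\circ$ for all $Y\in\Omega'$. Corollary 6 gives $Y_0\succeq\delta\lambda^{-k}T^kY^\circ$. Letting $k\to\infty$ and using (13), we get $Y_0\succeq\delta c(Y^\circ)X_*$.

**Step 5: the maximum principle.** Let $a$ be the supremum of the numbers $a'>0$ such that some $Y\in\Omega'$ satisfies $Y\succeq a'X_*$. By compactness, $a$ is finite and is attained at some $Y\in\Omega'$. Let $F$ be the distribution function of $Y/a$. Then $F$ is $C^1$, and $F'\le I_*\circ F$.

Suppose that this inequality is strict at a point $x_0$ with $u_0=F(x_0)\in(0,1)$. The set $\{F=u_0\}$ is either $\{x_0\}$ or a compact interval on which $F'=0$. By continuity, there is $\delta'>0$ such that $F'\le I_*\circ F-\delta'$ wherever $F$ is close enough to $u_0$.

Lower a supporting line of $I_*$ at $u_0$ slightly, and let $I$ be the minimum of this line and $I_*$. By strict concavity, $I$ is a profile that differs from $I_*$ only near $u_0$, and $F'\le I\circ F$.

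Lemma 12 now gives a log-concave $Y'$ with $Y\succeq aY'$ and $c(Y')>1$. By Corollary 6 and (13), every limit point $Y''\in\Omega'$ of the forward orbit of $Y$ satisfies $Y''\succeq a\,c(Y')X_*$. This contradicts the definition of $a$.

Therefore $F'=I_*\circ F$ wherever $0<F<1$. So $Y/a$ is a translate of $X_*$, and $\hat X_*\in\Omega$.

**Step 6: convergence.** Use Section 5 with an exponent $p'\in(p_*,p)$. By Step 5, $D(X_n)\to0$ along a subsequence. By (2) and (19),
$$W_{p'}(X_{n+1},TX_n)\le C\lambda_1^{-n}\sigma_n.$$
Start Proposition 11 at a sufficiently late time of the subsequence. It gives $c>0$ and $\rho\in(1/\lambda,1)$ with
$$W_2(\hat X_n,\hat X_*)\le C\rho^n,\qquad \sigma_n=c\lambda^n(1+O(\rho^n)).$$

It remains to identify the centering. We have
$$\mathbb EX_{n+1}-s\mathbb EX_n=\sigma_n\mathbb ET\hat X_n+O(1)=c\lambda^n(\lambda-s)\mathbb EX_*+O((\lambda\rho)^n).$$
So $t_n=\mathbb EX_n-c\lambda^n\mathbb EX_*$ satisfies $t_{n+1}-st_n=O((\lambda\rho)^n)$. Since $\lambda\rho<s$, we get $t_n=ms^n+O((\lambda\rho)^n)$ for some $m$. This proves (1). It also shows that $\lambda$ and $X_*$ do not depend on the choice made in Proposition 9.

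**Step 7: $\lambda<\sqrt s$.** We combine (1) with the argument of [2]. Take $\beta=\infty$ and Bernoulli weights with parameter $\pi/2$. Let $\partial_eX_n\in\{0,1\}$ be the change in $X_n$ when $\xi_e$ is switched from $0$ to $1$. If $\partial_eX_n=1$ and $\xi_e=1$, then $e$ lies on every optimal path. By symmetry, $\mathbb P(\partial_eX_n=1)\le Cb^{-n}$. Talagrand's inequality [16] gives
$$\operatorname{Var}X_n\le C\sum_e\frac{\|\partial_eX_n\|_2^2}{1+\log(\|\partial_eX_n\|_2/\|\partial_eX_n\|_1)}\le\frac{Cs^n}{n}.$$
Since $\operatorname{Var}X_n\sim c^2\lambda^{2n}$, we conclude that $\lambda<\sqrt s$. ∎

## 9. Proof of Theorem 2

**(a)** Since $\lambda>1$ and $X_*$ has no atoms, (1) implies $Q(X_n,h)\to0$ for every $h$. Suppose that strong disorder fails. If $\beta=\infty$, then $X_n$ has an atom of mass at least $\pi$ for all $n$. If $\beta<\infty$, then $Z_n/\mathbb EZ_n$ has mean one and does not tend to zero in probability. Along a subsequence, it therefore lies in a fixed compact subset of $(0,\infty)$ with probability bounded below. In both cases (1) fails.

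**(b)** Use (15) with single edges as blocks, so that $N=(bs)^n$. By (1), $\mathbb E|V_e-ms^n|\le C\lambda^n$. Write $\xi_e=q_\xi(U_e)$, and apply Bonferroni's inequality to the events
$$\{U_e>1-1/(4N),\ V_e\ge ms^n-2C\lambda^n\}.$$
Their union has probability at least $1/8-1/16$. On this union,
$$X_n\ge q_\xi(1-1/(4N))+ms^n-2C\lambda^n.$$
So (1) forces $q_\xi(1-(bs)^{-n}/4)\le C'\lambda^n$. Since $\lambda^{p_*}=bs$, this is the stated tail bound.

**(c)** We may assume that $\mathbb Ee^{\beta\xi}<\infty$. Let $\tilde{\mathbb P}$ have density $Z_n/\mathbb EZ_n$ with respect to $\mathbb P$. It is obtained by choosing a uniform path $\gamma$ and exponentially tilting the weights on $\gamma$. It suffices to find events whose probability tends to $0$ under $\mathbb P$ and to $1$ under $\tilde{\mathbb P}$. Let $\zeta_e$ be a bounded function of $\xi_e$ with mean zero and tilted mean one.

If $b<s$, consider $\sum_e\zeta_e$. Its mean is $0$ under $\mathbb P$ and $s^n$ under $\tilde{\mathbb P}(\cdot\mid\gamma)$. Its variance is $O((bs)^n)=o(s^{2n})$ under both. Chebyshev's inequality gives the events.

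If $b=s$, we use a quadratic statistic, as Giacomin, Lacoin and Toninelli [9] do for pinning models. For $e\ne e'$, let $k(e,e')$ be the probability that a uniform path contains both edges, and put $k(e,e)=0$. If the smallest block containing both edges has level $j$, then $k(e,e')=b^{-n-(j-1)}$ when they lie on the same branch of that block, and $k(e,e')=0$ otherwise. Hence, for every path $\gamma$ and edge $e$,
$$\sum_{e'\in\gamma}k(e,e')\le(s-1)nb^{-n},$$
with equality if $e\in\gamma$. Summing over $e\in\gamma$ and averaging over $\gamma$ gives $\sum_{e,e'}k(e,e')^2=(s-1)n$. Also $\sum_ek(e,e')\le1$.

The statistic $\sum_{e,e'}k(e,e')\zeta_e\zeta_{e'}$ has mean $0$ under $\mathbb P$ and mean $(s-1)n$ under $\tilde{\mathbb P}(\cdot\mid\gamma)$. Under either measure, its variance is at most
$$C\sum_{e,e'}k(e,e')^2+C\sum_e\Big(\sum_{e'\in\gamma}k(e,e')\Big)^2\le Cn.$$
Chebyshev's inequality again gives the events. ∎

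## References

1. T. Alberts, J. Clark, S. Kocić, The intermediate disorder regime for a directed polymer model on a hierarchical lattice, *Stochastic Process. Appl.* 127 (2017).
2. I. Benjamini, G. Kalai, O. Schramm, First passage percolation has sublinear distance variance, *Ann. Probab.* 31 (2003).
3. S. Bobkov, Extremal properties of half-spaces for log-concave distributions, *Ann. Probab.* 24 (1996).
4. S. Bobkov, Isoperimetric and analytic inequalities for log-concave probability measures, *Ann. Probab.* 27 (1999).
5. J. Clark, Weak-disorder limit at criticality for directed polymers on hierarchical graphs, *Comm. Math. Phys.* 386 (2021).
6. J. Cook, B. Derrida, Polymers on disordered hierarchical lattices: a nonlinear combination of random variables, *J. Stat. Phys.* 57 (1989).
7. B. Derrida, R. B. Griffiths, Directed polymers on disordered hierarchical lattices, *Europhys. Lett.* 8 (1989).
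8. B. Efron, Increasing properties of Pólya frequency functions, *Ann. Math. Statist.* 36 (1965).
9. G. Giacomin, H. Lacoin, F. Toninelli, Marginal relevance of disorder for pinning models, *Comm. Pure Appl. Math.* 63 (2010).
10. L. Goldstein, Normal approximation for hierarchical structures, *Ann. Appl. Probab.* 14 (2004).
11. H. Lacoin, G. Moreno, Directed polymers on hierarchical lattices with site disorder, *Stochastic Process. Appl.* 120 (2010).
12. T. Lewis, J. W. Thompson, Dispersive distributions, and the connection between dispersivity and strong unimodality, *J. Appl. Probab.* 18 (1981).
13. C. Monthus, T. Garel, Disorder-dominated phases of random systems: relations between tails exponents and scaling exponents, arXiv:0710.2198.
14. E. F. Moore, C. E. Shannon, Reliable circuits using less reliable relays, *J. Franklin Inst.* 262 (1956).
15. B. A. Rogozin, An estimate for the maximum of the convolution of bounded densities, *Theory Probab. Appl.* 32 (1987).
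16. M. Talagrand, On Russo's approximate zero-one law, *Ann. Probab.* 22 (1994).
17. J. Wehr, J.-M. Woo, Central limit theorems for nonlinear hierarchical sequences of random variables, *J. Stat. Phys.* 104 (2001).
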